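\documentclass{scrartcl}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Cp}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\Aut}{\mathrm{Aut}\,}
\newcommand{\re}{\mathrm{Re}\,}
\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}
\newcommand{\carre}{\hfill$\square$\medskip}

\begin{document}

\title{On bounded holomorphic functions on domains with Levi flat boundary --
The case of disc bundles over compact Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\noindent\sffamily\bfseries\large Abstract}\\
A disc bundle with Fuchsian holonomy over a compact Riemann surface is bounded by a real
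analytic Levi flat hypersurface with dense leaves. Two of these bundles are known to carry no
nonconstant bounded holomorphic function. We prove that they are the only ones. On all the
others the bounded holomorphic functions separate points, and the Carath\'eodory distance is
complete.
\end{abstract}

\section*{Introduction}

A compact Levi flat hypersurface is a severe obstacle to function theory. Its continuous CR
functions are constant along the leaves (cf. \cite{In,FZ}). If the leaves are dense, a domain
bounded by it therefore has no nonconstant holomorphic function which is continuous up to the
boundary. Yet such domains can be very convex. Diederich and Ohsawa showed in \cite{DO1} that
disc bundles over compact K\"ahler manifolds are weakly $1$-complete. In their work on
displacement rigidity \cite{DO2} they showed that the bundles with Fuchsian holonomy over a
compact Riemann surface are even Takeuchi $1$-convex. (See \cite{Ca} for general Levi flat
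hypersurfaces and \cite{ALS} for recent work on bundles.)
\smallskip\\
Between these facts lies the question which domains with Levi flat boundary carry nonconstant
\emph{bounded} holomorphic functions. It was raised by Adachi \cite{A1}, who traces it back to
S.~Frankel. There are easy examples with nondense leaves, for instance disc bundles which map
onto a bordered Riemann surface. For dense leaves, all results known to us are Liouville
theorems (cf. \cite{A1,A2}), and they reflect the ergodic theorems of Hopf \cite{Hopf} and
Garnett \cite{Ga}. We shall answer the question for the whole class of Fuchsian bundles
considered in \cite{DO2}. It turns out that the Liouville property is the exception.
\smallskip\\
Let $C=\D/G$ be a compact Riemann surface of genus $g>1$, where $\D$ is the unit disc and
$G\subset\Aut\D$ is the group of covering transformations. For a homomorphism
$\rho:G\to\Aut\D$ we let $G$ act on $\D^2$ by $\gamma(z,w)=(\gamma z,\rho(\gamma)w)$. The
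quotient $D=\D^2/G$ is a disc bundle over $C$, and it is a domain with real analytic Levi flat
boundary in the associated $\mathbb P^1$-bundle. We call $D$ \emph{Fuchsian} if $\rho$ is
injective with discrete image. We call it \emph{exceptional} if $\rho$ is conjugate to the
inclusion $G\subset\Aut\D$ by a holomorphic or antiholomorphic automorphism of $\D$. The
Fuchsian bundles over $C$ are those of Euler number $\pm(2g-2)$ (cf. \cite{Go}). They form two
copies of Teichm\"uller space, and each copy contains exactly one exceptional bundle.
\smallskip\\
Our starting point is the following fact about Poincar\'e series of weight zero.

\begin{prop}[Consequence of Proposition \ref{series}]
If $D$ is Fuchsian and not exceptional, there is a holomorphic function $\phi$ without zeros on
$\D^2$ such that $\sum_{\gamma\in G}|\phi\circ\gamma|$ is bounded on $\D^2$.
\end{prop}

A uniform version of it leads to the main result. (For the definitions see \S 1.)

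\begin{thm}\label{main}
Let $D$ be a Fuchsian disc bundle over a compact Riemann surface of genus $g>1$. Then $D$
carries a nonconstant bounded holomorphic function if and only if it is not exceptional. If it
is not exceptional, then
\begin{enumerate}
\item[a)] the bounded holomorphic functions separate the points of $D$;
\item[b)] the infinitesimal Carath\'eodory metric of $D$ is bounded below by a positive
constant times the Kobayashi metric;
\item[c)] all closed balls of the Carath\'eodory distance are compact. In particular this
distance is complete.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $D$ be Fuchsian and not exceptional. Then $D$ is convex with respect to its bounded
holomorphic functions and admits a bounded injective holomorphic immersion into $\Cp^5$. The
boundary $\del D$ carries an infinite dimensional space of bounded measurable CR functions,
each of which, unless it is constant, is nonconstant on almost every leaf. However, no
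nonconstant bounded holomorphic function on $D$ has a limit at any point of $\del D$.
\end{cor}

The two exceptional bundles are the Fuchsian bundles for which rigidity was proved in
\cite{DO2}. For them the Liouville property is known (cf. \cite{A1,A2}), and we recall the short
proof. The new part of the Theorem concerns all the other bundles.

For its proof we need the rigidity theorem of Bishop and Steger \cite{BS}, some elementary
hyperbolic geometry and, for c), Scott's theorem on subgroups of surface groups \cite{Sc}.
Poincar\'e series with bounded absolute sum were used on bordered Riemann surfaces by Earle and
Marden \cite{EM}, following Forelli \cite{Fo}. In their situation the group acts properly on an
open part of the circle. In ours, neither factor has such a part, and $\rho(G)$ is cocompact
just as $G$ is. What we use instead is that a long path cannot be typical for the hyperbolic
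metrics of both factors. The paths which are atypical for one factor are so rare that a positive
harmonic function on that factor can be large on all of them. This last step is the classical
device of Fatou and Privalov.

The method needs $\rho$ to be injective and discrete. It does not decide the question for other
holonomies, nor for general Levi flat hypersurfaces.

\section{Fuchsian disc bundles -- review and notation}

We write $d$ for the Poincar\'e distance of curvature $-1$ on $\D$. The Carath\'eodory distance
and the infinitesimal Carath\'eodory metric of $D$ are
$$c_D(p,q)=\sup_f d(f(p),f(q))\qquad\mbox{and}\qquad \sup_f|df(v)|,$$
where $f$ runs through the holomorphic maps $D\to\D$. The Kobayashi metric of $D$ lifts to the
metric
$$\|v\|=\max\left\{\frac{|v_1|}{1-|z|^2},\ \frac{|v_2|}{1-|w|^2}\right\}$$
at $(z,w)\in\D^2$. Functions on $D$ will be identified with $G$-invariant functions on $\D^2$.
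\smallskip\\
From now on $D$ is Fuchsian. Then $\Gamma=\rho(G)$ is torsion free and cocompact. The leaves of
$\del D$ are the images of the discs $\D\times\{\xi\}$, $|\xi|=1$. They are dense, because all
orbits of $\Gamma$ in $\del\D$ are dense. By the Dehn--Nielsen theorem there is a
diffeomorphism $h:\D\to\D$, which may reverse the orientation, with
$$h(\gamma z)=\rho(\gamma)h(z)\qquad(\gamma\in G).$$
It is bi-Lipschitz since $C$ is compact. After conjugating $\rho$ we may assume $h(0)=0$. The
bundle is exceptional precisely when $h$ can be chosen to be an isometry. We put
$$d_1(p,q)=d(p,q),\qquad d_2(p,q)=d(h(p),h(q)),\qquad \ell_i(\gamma)=d_i(0,\gamma0).$$
Thus $d_1$ and $d_2$ are $G$-invariant, each of them makes $\D$ a hyperbolic plane, and
$\ell_2(\gamma)=d(0,\rho(\gamma)0)$. The number of $\gamma$ with $\ell_i(\gamma)\le t$ grows
like $e^t$. The following theorem is the only place where we use that $D$ is not exceptional.

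\begin{thm}[Bishop--Steger \cite{BS}, cf. also \cite{Bu}]\label{BSthm}
If $D$ is not exceptional, there is a $\delta<1$ such that
$$\sum_{\gamma\in G}\exp\left(-\delta\,\frac{\ell_1(\gamma)+\ell_2(\gamma)}2\right)<\infty .$$
\end{thm}

The next two propositions contain the negative assertions of the Theorem and of the Corollary.
The argument for the first is that of Garnett \cite{Ga}.

\begin{prop}[cf. \cite{A1,A2}]\label{liouville}
If $D$ is exceptional, every bounded holomorphic function $f$ on $D$ is constant.
\end{prop}
{\em Proof:} Take $h$ holomorphic or antiholomorphic. Let $F(z,\xi)$ be the boundary values of
$f(z,\cdot)$. They depend holomorphically on $z$ as elements of $L^2(\del\D)$. The Poisson kernel
$\Pi(z,\xi)$ of the point $h(z)$ is harmonic in $z$, and the family of measures
$\Pi(z,\xi)|d\xi|$ is $G$-equivariant. Hence, with derivatives taken in $z$,
$$\omega=\int_{\del\D}\left(\Pi\,d^c|F|^2-|F|^2d^c\Pi\right)|d\xi|$$
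is a smooth $1$-form on $C$, and $d\omega=\int_{\del\D}\Pi\,dd^c|F|^2\,|d\xi|\ge0$. By Stokes'
theorem $d\omega=0$, so $f$ does not depend on $z$. It then descends to the compact surface
$\D/\Gamma$ and is constant. \carre

\begin{prop}\label{cluster}
If $f$ is a bounded holomorphic function on $D$, the upper limit of $|f|$ at every point of
$\del D$ equals $\sup_D|f|$.
\end{prop}
{\em Proof:} The functions $f(\cdot,w)$ are locally equicontinuous. So the upper limit
$v(z,\xi)$ of $|f|$ is the decreasing limit, as $r\to0$, of the continuous subharmonic functions
$z\mapsto\sup_{|w-\xi|<r}|f(z,w)|$. Thus $v$ is upper semicontinuous on $\del D$ and subharmonic
on the leaves. It attains its maximum, hence equals it on a whole leaf, hence by density
everywhere. By the maximum principle on the fibers this maximum is $\sup_D|f|$. \carre

\section{Poincar\'e series with bounded sums}

In this section $D$ is not exceptional. The constants $K,K_0,K_1$ and those implied by
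$O(\cdot)$ depend only on $G$, $\rho$ and $h$. The value of $K$ may change from line to line.
\smallskip\\
Let $[p,q]$ be the geodesic segment for $d_1$, and put
$$e_i(p,m,q)=d_i(p,m)+d_i(m,q)-d_i(p,q)\ \ge 0 .$$
We use the following standard facts (cf. \cite[III.H.1]{BH}). The first three hold also for
$d_2$ and its geodesics.
\begin{enumerate}
\item[(H1)] $e_1(p,m,q)=2\,d_1(m,[p,q])+O(1)$.
\item[(H2)] The points of $[m,p]$ and $[m,q]$ at the same distance $t\le e_1(p,m,q)/2$ from $m$
are at distance $O(1)$ from each other. The three sides of a triangle pass within distance
$O(1)$ of a common point.
\item[(H3)] Of the three sums $d_1(x,y)+d_1(p,q)$, \ $d_1(x,q)+d_1(p,y)$, \ $d_1(x,p)+d_1(q,y)$,
the largest exceeds the second largest by at most an absolute constant $c_0$.
\item[(H4)] $e_1=O(1+e_2)$ and $e_2=O(1+e_1)$.
\end{enumerate}
Here (H4) follows from (H1) and the Morse lemma, by which the segments for $d_1$ and $d_2$ with
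the same end points are at Hausdorff distance $O(1)$. We shall measure the difference of the two
metrics by
$$\sigma(p,q)=d_2(p,q)-d_1(p,q).$$
This function is symmetric, $G$-invariant and Lipschitz in each variable. By (H4),
\begin{equation}\label{additive}
\sigma(p,q)=\sigma(p,m)+\sigma(m,q)+O(1)\qquad\mbox{for } m\in[p,q].
\end{equation}

\begin{lem}\label{slide}
Let $i\in\{1,2\}$ and $Q\ge1$. Suppose that $e_i(x,p,q)\le Q$ and $e_i(p,q,y)\le Q$, and put
$L=d_i(p,q)$. Then $L\le d_i(x,y)+KQ$. If $p',q'$ is a second pair which satisfies the same two
inequalities and $d_i(p',q')=L$, then
$$d_i(p,p')=d_i(q,q')+O(Q).$$
\end{lem}
{\em Proof:} We drop the index $i$. If $L\le Q+c_0$, both assertions follow from the triangle
inequality. Let $L>Q+c_0$. By assumption
$$d(x,q)+d(p,y)\ \ge\ d(x,p)+d(q,y)+2L-2Q .$$
So the second sum in (H3) exceeds the third by more than $c_0$. The first sum is therefore at
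least the second minus $c_0$, which gives
$$d(x,y)\ \ge\ d(x,p)+L+d(q,y)-2Q-c_0 .$$
This proves the first assertion. It also shows that $e(x,p,y)$ and $e(x,q,y)$ are $O(Q)$. By
(H1), the points $p,q$, and likewise $p',q'$, lie within $O(Q)$ of the geodesic from $x$ to $y$.
With $s=d(x,\cdot)$ we obtain
$$d(p,p')=|s(p)-s(p')|+O(Q),\qquad d(q,q')=|s(q)-s(q')|+O(Q).$$
Since $s(q)=s(p)+L+O(Q)$ and $s(q')=s(p')+L+O(Q)$, the second assertion follows. \carre

We now construct the functions. For $p\in\D$ put
$$k_p(z)=\frac{1-|p|^2}{1-\overline pz}.$$
Then $0<k_p(0)\le4e^{-d(0,p)}$ and $|k_p(z)|\le k_p(0)/(1-|z|)$. From
$\re(1-\overline pz)\ge1-|p|$ we get $\re k_p\ge|k_p|^2/2$. Moreover
$$|k_p(z)|=\frac{\cosh\frac12d(0,z)}{\cosh\frac12d(0,p)\,\cosh\frac12d(p,z)} .$$
Hence
\begin{equation}\label{bump}
\re k_p(z)\ \ge\ \tfrac18\exp(-e_1(0,p,z)).
\end{equation}
So $\re k_p$ is positive, and it is bounded below at all $z$ for which $[0,z]$ passes near $p$.
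\smallskip\\
By Theorem \ref{BSthm} we can fix $0<\eps<1$ such that
$\sum_\gamma\exp\left(3\eps\ell_1-\frac12(\ell_1+\ell_2)\right)<\infty$. The two sets of
``atypical'' elements are
$$B_1=\{\gamma:\ \ell_2(\gamma)-\ell_1(\gamma)\le\eps\ell_1(\gamma)\},\qquad
B_2=\{\gamma:\ \ell_1(\gamma)-\ell_2(\gamma)\le\eps\ell_1(\gamma)\}.$$
On $B_i$ we have $e^{-\ell_i}\le\exp\left(\eps\ell_1-\frac12(\ell_1+\ell_2)\right)$. Since
$\ell_1=O(e^{\eps\ell_1})$, it follows that for $R\ge1$
\begin{equation}\label{rare}
\sum_{\gamma\in B_i,\ \ell_1(\gamma)\ge R}\ell_1(\gamma)\,e^{-\ell_i(\gamma)}=O(e^{-\eps R})
\qquad(i=1,2).
\end{equation}
Therefore the series
$$a_1=\sum_{\gamma\in B_1,\ \ell_1(\gamma)\ge R}\ell_1(\gamma)\,k_{\gamma0},\qquad
a_2=\sum_{\gamma\in B_2,\ \ell_1(\gamma)\ge R}\ell_1(\gamma)\,k_{\rho(\gamma)0}$$
converge locally uniformly on $\D$. For $p\in\D$ we put further
$$b_p=\sum_{j\in\Z,\ R\le j\le d(0,p)}k_{p_j},$$
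where $p_j$ is the point of $[0,p]$ at distance $j$ from $0$. The holomorphic functions
$a_1,a_2,b_p$ have nonnegative real part, and their values at $0$ are real and $O(e^{-\eps R})$.
If $j\le e_1(z,0,p)/2$, then $p_j$ is within $O(1)$ of $[0,z]$ by (H2). So (\ref{bump}) yields
\begin{equation}\label{behind}
e_1(z,0,p)\le K\,(R+\re b_p(z)).
\end{equation}
Finally, for $\eta\in G$ and $R\ge1$ we define on $\D^2$
$$u(z,w)=u_{\eta,R}(z,w)=a_1(z)+b_{\eta0}(z)+\left(a_2+b_{\rho(\eta)^{-1}0}\right)
\left(\rho(\eta)^{-1}w\right).$$
Then $\re u\ge0$, and at the point $q_\eta=(0,\rho(\eta)0)$ we have
\begin{equation}\label{base}
0\le u(q_\eta)\le Ke^{-\eps R}.
\end{equation}
The next proposition says that $\re u$ cannot be small at two distant points of one orbit.

\begin{prop}\label{key}
There is a $K_0\ge1$ with the following property. Let $\eta\in G$, $R\ge1$ and
$q=(z,w)\in\D^2$, and put $P(\alpha)=\re u_{\eta,R}(\alpha^{-1}q)$ for $\alpha\in G$. Then for
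all $\alpha,\alpha'\in G$, with $\kappa=\alpha^{-1}\alpha'$,
\begin{eqnarray}
\ell_1(\kappa)+\ell_1(\eta^{-1}\kappa\eta)&\le&K_0\,(R+P(\alpha)+P(\alpha')),\label{pair}\\
\ell_1(\eta)&\le&d(z,h^{-1}(w))+K_0\,(R+P(\alpha)).\label{far}
\end{eqnarray}
\end{prop}
{\em Proof:} Put $y=h^{-1}(w)$, $\beta=\alpha\eta$, $\beta'=\alpha'\eta$ and
$Q=R+P(\alpha)+P(\alpha')$. The number $P(\alpha)$ is the sum of the four nonnegative terms
$$\re a_1(\alpha^{-1}z),\qquad\re b_{\eta0}(\alpha^{-1}z),\qquad
\re a_2(\rho(\beta)^{-1}w),\qquad\re b_{\rho(\eta)^{-1}0}(\rho(\beta)^{-1}w).$$

We first use the second and the fourth term. By (\ref{behind}) and invariance,
$e_1(z,\alpha0,\beta0)$ and $e_2(\alpha0,\beta0,y)$ are $O(Q)$. By (H4) the same holds with
$e_1$ and $e_2$ interchanged, and all of this holds also for $\alpha',\beta'$. Moreover
$d_i(\alpha0,\beta0)=\ell_i(\eta)=d_i(\alpha'0,\beta'0)$. So Lemma \ref{slide} applies for both
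metrics. Its first assertion, with $i=1$ and $\alpha'=\alpha$, gives (\ref{far}). Its second
assertion, for $i=1$ and $i=2$, gives
\begin{equation}\label{same}
\sigma(\alpha0,\alpha'0)=\sigma(\beta0,\beta'0)+O(Q).
\end{equation}

Next we use the first and the third term. We claim that
\begin{eqnarray}
\eps\,d_1(\alpha0,m)-\sigma(\alpha0,m)&\le&KQ\qquad\mbox{for }m\in[\alpha0,z],\label{ray1}\\
\eps\,d_1(\beta0,m)+\sigma(\beta0,m)&\le&KQ\qquad\mbox{for }m\in[\beta0,y].\label{ray2}
\end{eqnarray}
For (\ref{ray1}), choose $\gamma\in G$ such that $\alpha\gamma0$ is within $O(1)$ of $m$. The
left hand side is then
$$\eps\ell_1(\gamma)-(\ell_2(\gamma)-\ell_1(\gamma))+O(1).$$
If $\gamma\notin B_1$, this is at most $K$. In any case it is at most $K(1+\ell_1(\gamma))$,
which settles the case $\ell_1(\gamma)<R$. In the remaining case $\gamma$ occurs in the series
$a_1$. Since $e_1(0,\gamma0,\alpha^{-1}z)=O(1)$, (\ref{bump}) gives
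$\ell_1(\gamma)\le K\,\re a_1(\alpha^{-1}z)\le KQ$. This proves (\ref{ray1}).

For (\ref{ray2}), choose $\beta\gamma0$ within $O(1)$ of $m$. Now the left hand side is
$\eps\ell_1(\gamma)-(\ell_1(\gamma)-\ell_2(\gamma))+O(1)$, and only the case
$\gamma\in B_2$, $\ell_1(\gamma)\ge R$ needs an argument. By (H4),
$$e_1(0,\rho(\gamma)0,\rho(\beta)^{-1}w)=e_2(\beta0,\beta\gamma0,y)=O(1).$$
So $\ell_1(\gamma)\le K\,\re a_2(\rho(\beta)^{-1}w)\le KQ$, and (\ref{ray2}) follows. The same
two estimates hold for $\alpha'$ and $\beta'$.

By (H2) there is a point of $[\alpha0,\alpha'0]$ within $O(1)$ of both $[\alpha0,z]$ and
$[\alpha'0,z]$. We cut the segment there, and apply (\ref{additive}) and the estimate
(\ref{ray1}) for $\alpha$ and for $\alpha'$. In the same way we treat the triangle
$\beta0,\beta'0,y$ with (\ref{ray2}). The result is
\begin{eqnarray*}
\eps\,d_1(\alpha0,\alpha'0)-\sigma(\alpha0,\alpha'0)&\le&KQ,\\
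\eps\,d_1(\beta0,\beta'0)+\sigma(\beta0,\beta'0)&\le&KQ.
\end{eqnarray*}
When these are added, the terms with $\sigma$ cancel up to $O(Q)$ by (\ref{same}). Since
$d_1(\alpha0,\alpha'0)=\ell_1(\kappa)$ and $d_1(\beta0,\beta'0)=\ell_1(\eta^{-1}\kappa\eta)$,
we obtain (\ref{pair}). \carre

We put $N=12K_0$ and
$$\phi_{\eta,R}=\exp(-Nu_{\eta,R}).$$
This function is holomorphic on $\D^2$, has no zeros, and $|\phi_{\eta,R}|\le1$.

\begin{prop}\label{series}
There is a constant $K_1$ such that the following holds.
\begin{enumerate}
\item[1)] $\sum_{\gamma\in G}|\phi_{\eta,1}(\gamma q)|\le K_1$ for all $\eta\in G$ and
$q\in\D^2$.
\item[2)] For fixed $R$ and $q$, the sum $\sum_{\gamma\in G}|\phi_{\eta,R}(\gamma q)|$ tends to
$0$ as $\ell_1(\eta)\to\infty$.
\item[3)] Let $G'\subset G$ be a subgroup such that
$\ell_1(\kappa)+\ell_1(\eta^{-1}\kappa\eta)\ge2K_0R$ for all $\kappa\in G'\setminus\{1\}$. Then
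for every coset $\Lambda\in G/G'$ and every $q\in\D^2$,
$$\sum_{\alpha\in\Lambda}|\phi_{\eta,R}(\alpha^{-1}q)|\le1+K_1e^{-R}.$$
\end{enumerate}
\end{prop}
{\em Proof:} We have $|\phi_{\eta,R}(\alpha^{-1}q)|=e^{-NP(\alpha)}$. By (\ref{pair}) the
sublevel sets of $P$ are finite, so $P$ has a minimum on every nonempty subset of $G$.

Let $\alpha_0$ be a minimum point on $G$. Then (\ref{pair}) gives
$\ell_1(\kappa)\le K_0(R+2P(\alpha_0\kappa))$, that is,
$\frac N2P(\alpha_0\kappa)\ge3\ell_1(\kappa)-\frac N4R$. Hence
$$\sum_{\alpha\in G}e^{-NP(\alpha)}\ \le\ e^{-NP(\alpha_0)/2}\,e^{NR/4}
\sum_{\kappa\in G}e^{-3\ell_1(\kappa)} .$$
The last series converges, which proves 1). By (\ref{far}), $P(\alpha_0)\to\infty$ as
$\ell_1(\eta)\to\infty$, which proves 2).

For 3), let $\alpha_0$ be a minimum point on $\Lambda$. Let $\kappa\in G'\setminus\{1\}$ and
$s=\ell_1(\kappa)+\ell_1(\eta^{-1}\kappa\eta)$. Since $K_0R\le s/2$, (\ref{pair}) gives
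$P(\alpha_0\kappa)\ge s/(4K_0)$. Thus
$$NP(\alpha_0\kappa)\ge3s\ge R+2\ell_1(\kappa).$$
The term of $\alpha_0$ is at most $1$, and the other terms add up to at most
$e^{-R}\sum_\kappa e^{-2\ell_1(\kappa)}$. \carre

\section{Proof of the theorem}

By Proposition \ref{liouville} it remains to prove a), b) and c) for a bundle which is not
exceptional. Let $\psi$ be holomorphic on $\D^2$ with $\sum_\gamma|\psi\circ\gamma|\le M$. By
Vitali's theorem the series
$$\Theta\psi=\sum_{\gamma\in G}\psi\circ\gamma$$
converges locally uniformly. Its sum is a holomorphic function on $D$, bounded by $M$. We denote
by $\tau>0$ the length of the shortest closed geodesic of $C$.
\medskip\\
{\em Proof of a).} Let $q,q'\in\D^2$ lie in different orbits, and put
$\phi=\phi_{1,1}/\phi_{1,1}(q)$. Only finitely many points of the two orbits satisfy
$|\phi|>1/2$. Choose a polynomial $b$ with $b(q)=1$ which vanishes at all of these points except
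$q$. The functions $f_\nu=\Theta(b\,\phi^\nu)$, $\nu\ge1$, are bounded on $D$. Since $G$ acts
freely, dominated convergence gives $f_\nu(q)\to1$ and $f_\nu(q')\to0$ as $\nu\to\infty$.
\medskip\\
{\em Proof of b).} Both $G$ and $\Gamma$ are cocompact. So every point of $D$ has a lift
$q=(z_0,w_0)$ with $d(z_0,0)=O(1)$ and $d(w_0,\rho(\eta)0)=O(1)$ for some $\eta\in G$. By
(\ref{base}) and Harnack's inequality, $\re u_{\eta,1}(q)=O(1)$. Hence
$\phi=\phi_{\eta,1}/\phi_{\eta,1}(q)$ satisfies
$$\phi(q)=1,\qquad\sum_{\gamma\in G}|\phi\circ\gamma|\le S\quad\mbox{on }\D^2,$$
where $S$ does not depend on $q$.

Let $v$ be a tangent vector at $q$ with $\|v\|=1$. Composing one of the two projections with an
automorphism of $\D$, we get $\lambda:\D^2\to\D$ with $\lambda(q)=0$ and $|d\lambda(v)|=1$. The
set $E$ of all $\gamma\ne1$ with $|\phi(\gamma q)|>1/4$ has fewer than $4S$ elements. Let $b(z)$
be the finite Blaschke product with double zeros at the points $\gamma z_0$, $\gamma\in E$. As
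$d(z_0,\gamma z_0)\ge\tau$, we have
$$|b(z_0)|\ge c_1:=\left(\tanh\tfrac\tau2\right)^{8S}.$$
For $\nu\ge2$ put $f=\Theta(\lambda\,b\,\phi^\nu)$. Then $|f|\le S^\nu$. We compute $df(v)$ term
by term. The term of $\gamma=1$ has modulus $|b(z_0)|\ge c_1$, and the terms of $\gamma\in E$
vanish. The action of $G$ preserves $\|\cdot\|$. By the Schwarz lemma, $|d(\lambda b)|\le1$ and
$|d\phi|\le S$ on unit vectors. So the remaining terms contribute at most
$$\sum_{\gamma\notin E\cup\{1\}}\left(|\phi(\gamma q)|^\nu+\nu S\,|\phi(\gamma q)|^{\nu-1}\right)
\ \le\ (1+\nu S)\,4^{2-\nu}S .$$
We fix $\nu$, depending only on $S$ and $\tau$, such that this is at most $c_1/2$. Then
$|df(v)|\ge c_1/2$. The Carath\'eodory length of $v$ is therefore at least $c_1/(2S^\nu)$.
\medskip\\
{\em Proof of c).} Fix $p\in\D^2$. Suppose that some sequence leaves every compact subset of $D$
while its Carath\'eodory distance from $p$ stays bounded. As in b), we can move its points by a
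bounded Kobayashi distance and assume that they are the images of $q_n=q_{\eta_n}$. Then
$\ell_1(\eta_n)\to\infty$.

We want to apply part 3) of Proposition \ref{series} with large $R$. This may be impossible for
$G'=G$, because the points $q_n$ may stay close to a short loop of $D$. So we first construct
suitable subgroups of small index.

By a diagonal argument we may assume that for each $\kappa\in G$ the sequence
$\eta_n^{-1}\kappa\eta_n$ is either eventually constant or tends to infinity. The elements of
the first kind form a subgroup $Z$. Any two of them commute with a common element
$\eta_m\eta_n^{-1}\ne1$. Centralizers of nontrivial elements of $G$ are cyclic. Hence $Z$ is
abelian, and so it lies in an infinite cyclic group $\langle\kappa_0\rangle\subset G$.

By Scott's theorem \cite{Sc}, $\kappa_0$ is represented by a simple closed curve in some finite
covering of $C$. If this curve separates, we pass to the double covering defined by a
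homomorphism to $\Z/2$ which is nontrivial on both sides. There it lifts to a nonseparating
curve. So there are a subgroup $G_0\ni\kappa_0$ of finite index and a homomorphism
$\chi:G_0\to\Z$ with $\chi(\kappa_0)\ne0$. For $j\ge1$ put
$$G_j=\chi^{-1}\left(j\chi(\kappa_0)\Z\right).$$
The index $I_j$ of $G_j$ in $G$ is at most a constant times $j$, and
$G_j\cap\langle\kappa_0\rangle=\langle\kappa_0^j\rangle$.

Only finitely many $\kappa\in G_j\setminus\{1\}$ have $\ell_1(\kappa)<j\tau$. None of them lies
in $Z$, because $\ell_1\ge j\tau$ on $\langle\kappa_0^j\rangle\setminus\{1\}$. Consequently, for
fixed $j$ and all large $n$,
\begin{equation}\label{thick}
\ell_1(\kappa)+\ell_1(\eta_n^{-1}\kappa\eta_n)\ge j\tau\qquad
\mbox{for all }\kappa\in G_j\setminus\{1\}.
\end{equation}

Now fix $j$ so large that $R=j\tau/(2K_0)\ge1$, and let $n$ be large. Put
$\phi=\phi_{\eta_n,R}$ and
$$f_\Lambda=\sum_{\alpha\in\Lambda}\phi\circ\alpha^{-1}\qquad(\Lambda\in G/G_j).$$
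These are $I_j$ holomorphic functions on $\D^2$, and $G$ permutes them. By (\ref{thick}),
Proposition \ref{series} and (\ref{base}) there is a number $\theta=Ke^{-\eps R}$ such that
$$\sum_{\alpha\in\Lambda}|\phi\circ\alpha^{-1}|\le1+\theta\quad\mbox{on }\D^2,\qquad
1-\theta\le\phi(q_n)\le1 .$$
Therefore
$$U=\sum_{\Lambda\in G/G_j}\frac{\theta}{1+2\theta-f_\Lambda}$$
is a holomorphic function on $D$, and each of its terms has positive real part.

For the trivial coset $\Lambda=G_j$, the terms of $f_\Lambda(q_n)$ other than $\phi(q_n)$ have
absolute sum at most $2\theta$. So the number $1+2\theta-f_\Lambda(q_n)$ has modulus at most
$5\theta$ and real part at least $\theta$. This gives
$$\re U(q_n)\ge\tfrac1{25}.$$
On the other hand, part 2) of Proposition \ref{series} shows that $|f_\Lambda(p)|\le1/2$ for all
$\Lambda$ if $n$ is large. Then
$$\re U(p)\le2I_j\theta .$$
The Poincar\'e distance of two points of the right half plane is at least the logarithm of the
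ratio of their real parts. Hence
$$\liminf_{n\to\infty}c_D(p,q_n)\ \ge\ \log\frac1{50\,I_j\theta}.$$
As $j\to\infty$, the index $I_j$ grows at most linearly and $\theta$ decays exponentially. So
$c_D(p,q_n)\to\infty$, a contradiction. \hfill Q.E.D.
\medskip\\
{\em Proof of Corollary \ref{cor}.} Let $A\subset D$ be compact and $p\in A$. By the Schwarz
lemma there is an $r<1$ such that $|f|\le r$ on $A$ for all holomorphic $f:D\to\D$ with
$f(p)=0$. The hull of $A$ with respect to the bounded holomorphic functions is therefore
contained in a closed Carath\'eodory ball about $p$. It is compact by c).

By a) and b), finitely many bounded holomorphic functions define a map which is injective and
immersive on $A$. Append them to a given element of $H^\infty(D)^5$ and project generically back
to $\Cp^5$ (cf. \cite[Section 5.3]{Ho}). This shows that the elements of $H^\infty(D)^5$ which
are injective and immersive on $A$ are dense. They also form an open set. Baire's theorem,
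applied to an exhaustion of $D$, yields a bounded injective immersion.

Let $f$ be bounded and holomorphic on $D$. For almost every $\xi\in\del\D$, the nontangential
limit $F(z,\xi)$ exists for all $z$ in a countable dense set. By Vitali's theorem it then exists
for all $z$ and is holomorphic in $z$. So $F$ is a bounded measurable CR function on $\del D$,
and it determines $f$. If $f$ is not constant, it depends on $z$, because $\D/\Gamma$ is
compact. Then $f(z_1,\cdot)-f(z_2,\cdot)\not\equiv0$ for some $z_1,z_2$, and its boundary values
are nonzero almost everywhere. Thus $F$ is nonconstant on almost every leaf. The space of these
$F$ is infinite dimensional by a).

Finally, if $f$ has the limit $c$ at a point of $\del D$, Proposition \ref{cluster} applied to
$f-c$ gives $f\equiv c$. \carre

\begin{rem}\rm
The exterior of $D$ in the associated $\mathbb P^1$-bundle is the disc bundle of the conjugate
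homomorphism $\overline\rho$ (cf. \cite{DO2}). It is exceptional if and only if $D$ is. So in
all other cases $\del D$ divides a projective surface into two Carath\'eodory complete domains.
\end{rem}

\begin{rem}\rm
The bundle $D$ is also the covering of the product $C\times(\D/\Gamma)$ which belongs to the
graph of $\rho$. In this form Theorem \ref{main} is a function theoretic companion to the
rigidity criteria of \cite{BS}. An isomorphism between the fundamental groups of two compact
Riemann surfaces of genus $g>1$ is induced by a conformal or anticonformal map if and only if
the associated covering of their product has no nonconstant bounded holomorphic function.
\end{rem}

\makeatletter \renewcommand{\@biblabel}[1]{\hfill#1.}\makeatother
\end{document}
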